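\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}

\title[Time-dependent slow bonds]{Hydrodynamic Limit for Exclusion Processes
with time-dependent slow bonds: existence in dimension one and failure in
dimension $\ge 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let the bonds of $\bb Z^d$ carry time-dependent rates in $[0,1]$ whose law is
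stationary and ergodic under space-time shifts. If the rates do not depend on
time, the random walk and the symmetric exclusion process that they define
always have a diffusive limit, however slow the bonds are. We show that this
remains true for time-dependent rates if and only if $d=1$. For $d\ge2$ we
construct positive rates, with finite inverse moments of every order less than
one, for which the diffusion coefficient in one direction is zero along one
sequence of scales and almost one along another. Hence there is no central
limit theorem, even annealed, and no hydrodynamic limit. The environment is
made of membranes of slow bonds that open and close periodically. For $d=1$ we
prove the quenched invariance principle and the hydrodynamic limit with no lower
bound on the rates. The limit is non-degenerate as soon as the time that a bond
needs to accumulate a unit of rate has a finite first moment, and this exponent
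is optimal.
\end{abstract}

\maketitle

\section{Introduction}

In the symmetric exclusion process each site of a graph holds at most one
particle, and each bond swaps the contents of its endpoints at a prescribed
rate. The collection of rates is the environment. A single particle performs
the random walk that has these rates as conductances, and the large scale
behavior of this walk determines that of the particle density. In this paper
the graph is $\bb Z^d$, and the rates are random, depend on time and are bounded
by one. They may be arbitrarily small.

For environments that do not depend on time, slow bonds are no obstacle to the
existence of a diffusive limit. By the results of Kipnis and Varadhan \cite{kv}
and of De Masi, Ferrari, Goldstein and Wick \cite{dfgw}, the walk among bounded
ergodic conductances satisfies an annealed invariance principle. Faggionato
\cite{f} proved the almost sure hydrodynamic limit in a setting that includes
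this one. Slow bonds can only make the diffusion matrix degenerate. The
counterexample of Barlow, Burdzy and Tim\'ar \cite{bbt} concerns the quenched
law and has conductances of infinite mean.

When the rates depend on time, the environment seen from the particle is in
general not reversible, and the known theorems for general ergodic environments
restrict the slow bonds. Andres \cite{a} treated uniformly elliptic mixing
rates. Andres, Chiarini, Deuschel and Slowik \cite{acds} proved a quenched
invariance principle in $d\ge2$ which, for bounded rates, requires an inverse
moment of order $q>d/2$. Biskup and Rodriguez \cite{br} allow the rates to
vanish, provided that the time $T$ needed by a bond to accumulate a unit of rate
has a moment of order larger than $4d$. In dimension one, after Deuschel and
Slowik \cite{ds}, Biskup \cite{b} assumed that the rates and their inverses are
integrable, and Biskup and Pan \cite{bp} assumed bounded rates and a moment of
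$T$ of order larger than three. Redig, Saada and Sau \cite{rss} obtained the
hydrodynamic limit taking an invariance principle as a hypothesis. These works
leave a basic question open. Does a lower bound on the rates serve only to make
the limit non-degenerate, as in the static case, or is it needed for a limit to
exist?

We answer this question in every dimension. If $d=1$, the quenched invariance
principle and the hydrodynamic limit hold in every bounded ergodic environment,
and a first moment of $T$ makes the diffusion coefficient positive. If $d\ge2$,
both can fail, and so can the annealed central limit theorem. In our example the
rates have inverse moments of every order $q<1$. In the plane, therefore, the
condition $q>1$ of \cite{acds} is sharp, up to the endpoint, even for the
existence of a possibly degenerate annealed limit.

The example rests on an idea of Franco, Neumann and Valle \cite{fnv}. A membrane
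of bonds with rates of order $w^{-1}$ has no volume on the scale $w$, but it
survives in the limit, and it can be analyzed by adding multiples of indicator
functions to the test functions. We use membranes that open and close, and we
let the coefficients of the indicators depend on time. Horizontal membranes cut
the plane into long lanes. A stack of lanes is interrupted at regular intervals
by a column, which is put in contact with the lanes on its left one at a time,
from bottom to top, and then with those on its right, from top to bottom. Like a
regenerative heat exchanger, the column transmits a steady current almost
without loss, so the horizontal diffusion coefficient hardly changes. A single
particle, however, stays between two consecutive columns for much longer than
the square of their distance. We repeat this on infinitely many scales, by
superposing periodic patterns as in \cite{bbt}.

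In dimension one we use, as in \cite{b,bp}, a harmonic coordinate built from a
stationary solution of the equation for its gradient. The new point is an
alternative: either such a solution exists, or the walk does not move on the
diffusive scale.

Section \ref{s2} contains the definitions and the statements. Section \ref{s3}
studies the effect of the membranes on a periodic medium. The scaling limits
are proved in Section \ref{s4}.

\section{Notation and Results}\label{s2}

Let $e_1,\dots,e_d$ be the canonical basis of $\bb R^d$. A vector field $j$ on
$\bb Z^d$ is regarded as a function on bonds, $j_i(x)$ being its value on
$[x,x+e_i]$. Products and quotients of vector fields are taken bond by bond. We
write
\[
\nabla_ih(x)=h(x+e_i)-h(x),\qquad
\dv j(x)=\sum_{i=1}^d\big[j_i(x)-j_i(x-e_i)\big],\qquad \Delta=\dv\nabla .
\]

Let $(\Omega,\mc F,\bb P)$ be a countably generated probability space with a
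jointly measurable, measure preserving and ergodic action $\{\tau_{t,x}\}$ of
$\bb R\times\bb Z^d$. For a random variable $F$ we put
$F(t,x)=F\circ\tau_{t,x}$. An \emph{environment} is a random vector
$a:\Omega\to[0,1]^d$. The rate of the bond $[x,x+e_i]$ at time $t$ is
$a_i(t,x)$.

Given $\omega\in\Omega$, the exclusion process $\{\eta_t\}$ is the Markov process
on $\{0,1\}^{\bb Z^d}$ whose generator at time $t$ acts on local functions by
\[
L_tg(\eta)=\sum_{x\in\bb Z^d}\sum_{i=1}^d a_i(t,x)\big[g(\eta^{x,x+e_i})-g(\eta)\big],
\]
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ interchanged. See
\cite{rss} for its construction. Its law with initial distribution $\mu$ is
denoted by $\mathbf P^\omega_\mu$.

\subsection{The random walk}

Let $\{X_t\}$ be the random walk with generator
$\bb L_th=\dv(a(t,\cdot)\nabla h)$. We write $E^\omega_{s,x}$ for the expectation
when it starts from $x$ at time $s$. By default it starts from the origin at
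time zero. For a symmetric non-negative matrix $A$, let $B^A$ be the Brownian
motion with covariance $2A$ and $S^A_t$ its semigroup.

\begin{definition}
The walk has \emph{diffusion matrix $A$ along a sequence} of integers
$N\to\infty$ if, for $\bb P$-almost every $\omega$, the process
$\{N^{-1}X_{tN^2}:t\ge0\}$ converges in law to $B^A$ along this sequence, in the
Skorohod topology.
\end{definition}

\begin{theorem}\label{t2}
Let $d\ge2$ and $\eps\in(0,1)$. Let $\Phi:[1,\infty)\to[0,\infty)$ be
non-decreasing, with $\Phi(s)/s\to0$ as $s\to\infty$. There exist an environment
satisfying
\[
0<a_i\le1,\qquad \bb E\,\Phi(1/a_i)<\infty,\qquad i=1,\dots,d,
\]
a number $D\in[1-\eps,1]$ and two sequences $\{N_k\}$, $\{N'_k\}$ such that the
walk has diffusion matrix
\[
\diag(0,0,1,\dots,1)\ \text{ along }\{N_k\},\qquad
\diag(D,0,1,\dots,1)\ \text{ along }\{N'_k\}.
\]
In particular $X_t/\sqrt t$ does not converge in law, either for almost every
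fixed $\omega$ or after averaging over $\omega$.
\end{theorem}

For a given bond, say $[0,e_1]$, let
\[
T=\inf\Big\{t\ge0:\int_0^ta_1(s,0)\,ds\ge1\Big\}.
\]

\begin{theorem}\label{t1}
Let $d=1$. For every environment there is a constant $D\ge0$ such that the walk
has diffusion coefficient $D$ along the whole sequence of integers. If
$\bb E\,T<\infty$, then $D>0$.
\end{theorem}

\begin{remark}
If $T>s$, then $a_1(\cdot,0)<2/s$ on at least half of $[0,s]$. Hence
$\bb P(T>s)\le2\,\bb P(a_1<2/s)$. With $\Phi(s)=s/(1+\log s)$, Theorem \ref{t2}
thus gives an environment in which both $1/a_i$ and $T$ have moments of every
order less than one. In a static one-dimensional environment $T=1/a$ and
$D=1/\bb E[1/a]$, so the first moment in Theorem \ref{t1} cannot be replaced by a
lower one.
\end{remark}

\subsection{The hydrodynamic equation}

For $H\in C_c(\bb R^d)$, let
\[
\pi^N_t(H)=N^{-d}\sum_xH(x/N)\,\eta_{tN^2}(x).
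\]
Measures $\mu_N$ are \emph{associated} to a measurable profile
$\gamma:\bb R^d\to[0,1]$ if $\pi_0^N(H)\to\int H\gamma\,du$ in
$\mu_N$-probability for all such $H$. We say that \emph{the hydrodynamic limit
holds with matrix $A$ along a sequence} if, for almost every $\omega$, the
following is true. For every $\gamma$, all associated $\mu_N$, every $t\ge0$ and
every $H\in C_c(\bb R^d)$,
\[
\pi^N_t(H)\longrightarrow\int H(u)\rho(t,u)\,du
\quad\text{in $\mathbf P^\omega_{\mu_N}$-probability}
\]
along the sequence, where $\rho(t,\cdot)=S^A_t\gamma$ is the solution of
\begin{equation}\label{pde}
\p_t\rho=\sum_{i,j}A_{ij}\,\p_{u_i}\p_{u_j}\rho,\qquad\rho(0,\cdot)=\gamma .
\end{equation}

\begin{theorem}\label{t3}
{\rm(a)} If $d=1$, the hydrodynamic limit holds in every environment, along the
whole sequence, with the coefficient $D$ of Theorem \ref{t1}.

{\rm(b)} If $d\ge2$, in the environment of Theorem \ref{t2} it holds along
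$\{N_k\}$ and along $\{N_k'\}$, with the two different matrices given there. In
particular, for $\gamma(u)=(1+\cos u_1)/2$ and almost every $\omega$, the
empirical measure $\pi^N_t$ has no limit at any time $t>0$.
\end{theorem}

\section{Membranes in a periodic medium}\label{s3}

In this section $d=2$. A function on $\bb R\times\bb Z^2$ is called periodic if
it has an integer period in each variable, and $\av{\cdot}$ is its average over
a period cell. A \emph{medium} is a periodic function
$a:\bb R\times\bb Z^2\to(0,1]^2$ which is constant in time on each interval
$[k,k+1)$, $k\in\bb Z$. It takes finitely many values. For periodic vector fields
we put $\|F\|_a^2=\av{F\cdot aF}$ and $\|F\|_{1/a}^2=\av{F\cdot F/a}$. The letter
$C$ denotes absolute constants, and $C(a)$ constants that depend only on the
medium $a$.

\begin{definition}
An \emph{admissible pair} $(\psi,j)$ consists of a periodic function $\psi$,
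Lipschitz in time, and a bounded periodic vector field $j$, such that
$\p_t\psi+\dv j=0$.
\end{definition}

Every admissible pair satisfies
\begin{equation}\label{orth}
\av{j\cdot\nabla\psi}=\av{\psi\,\p_t\psi}=0 .
\end{equation}

We recall some classical facts. If $b$ is bounded and periodic with $\av b=0$,
the equation
\begin{equation}\label{poisson}
\p_t\varphi+\bb L_t\varphi=b
\end{equation}
has a periodic solution, unique up to a constant. Indeed, the spatial mean of
$\varphi$ is found by integrating that of $b$, and on functions with zero spatial
mean the backward evolution over one period is a strict contraction. For
$e\in\bb R^2$, let $\varphi_e$ be the solution with $b=-\dv(ae)$ and zero spatial
mean. Put
\[
J_e=a(e+\nabla\varphi_e),\qquad Ae=\av{J_e}.
\]
We call $A$ the \emph{effective matrix} of $a$. The pair $(\varphi_e,J_e)$ is
admissible, so $e\cdot Ae=\|e+\nabla\varphi_e\|_a^2$ by \eqref{orth}. Since
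$a\le1$, the Schwarz inequality gives $0\le e\cdot Ae\le|e|^2$.

A medium is \emph{symmetric} if, as a function on bonds, it is invariant under
the reflection $x_2\mapsto-1-x_2$. In this case $A$ is diagonal, by the
uniqueness of $\varphi_e$. Moreover, from any starting point in space-time,
\begin{equation}\label{perclt}
\{N^{-1}X_{tN^2}:t\ge0\}\ \text{ converges in law to }B^A .
\end{equation}
To see this, note that $e\cdot X_t+\varphi_e(t,X_t)$ is a martingale with bounded
jumps. Its bracket is the integral along the path of a periodic function with
average $2\,e\cdot Ae$. By \eqref{poisson} and Dynkin's formula, this integral is
$2t\,e\cdot Ae+O(\sqrt t)$ in $L^2$, and the martingale invariance principle
applies.

The next two lemmas extract different information from an admissible pair. The
first is a parabolic form of the estimate of Prager and Synge \cite{ps}.

\begin{lemma}\label{test}
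For every admissible pair $(\psi,j)$ and every $e\in\bb R^2$,
\[
|Ae-\av j|\le\|j-a(e+\nabla\psi)\|_{1/a}.
\]
\end{lemma}

\begin{proof}
We have $j-a(e+\nabla\psi)=(j-J_e)-a\nabla(\psi-\varphi_e)$. By \eqref{orth},
applied to the pair $(\psi-\varphi_e,j-J_e)$, the two terms are orthogonal for
$\|\cdot\|_{1/a}$. It remains to note that
$|\av{j-J_e}|\le\|j-J_e\|_{1/a}$, because $a\le1$.
\end{proof}

By the \emph{stationary walk} in a medium we mean the walk obtained after
translating the medium, together with all the periodic functions under
consideration, by a uniform point of a common period cell. Its law and
expectation are denoted by $P$ and $E$. The proof below is the
forward--backward martingale argument of Lyons and Zheng \cite{lz}.

\begin{lemma}\label{fb}
For every admissible pair $(\psi,j)$ and every $t>0$,
\[
E\Big[\sup_{s\le t}|\psi(s,X_s)-\psi(0,X_0)|^2\Big]
\le Ct\,\big(\|\nabla\psi\|_a^2+\|j\|_{1/a}^2\big).
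\]
\end{lemma}

\begin{proof}
Let $F$ be a bounded periodic vector field. Denote by $Y^F_s$ the sum, over the
jumps up to time $s$, of the current value of $F$ on the bond crossed, with the
sign $+$ for a jump $+e_i$ and the sign $-$ for a jump $-e_i$. Put
$I^F_s=\int_0^s\dv(aF)(r,X_r)\,dr$. Then $Y^F-I^F$ is a martingale, and its second
moment at time $t$ is $2t\|F\|_a^2$.

The generators are symmetric and the position on the spatial period torus is
uniform. Hence, given the time translation, the path on this torus reversed at
time $t$ is a walk in the time-reversed medium with a uniform starting site.
Reversal changes the sign of each jump and leaves the time integral unchanged.
Therefore $s\mapsto(Y^F+I^F)_t-(Y^F+I^F)_{t-s}$, made right continuous, is a
martingale for the reversed filtration, with the same second moment at time $t$.
Doob's inequality gives
\[
E\Big[\sup_{s\le t}|Y^F_s|^2+\sup_{s\le t}|I^F_s|^2\Big]\le Ct\,\|F\|_a^2 .
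\]
The lemma follows, since
$\psi(s,X_s)-\psi(0,X_0)=Y^{\nabla\psi}_s-I^{j/a}_s$.
\end{proof}

The main result of the section says that a sparse change of a medium can stop
the walk on one scale while preserving its horizontal diffusion coefficient.

\begin{proposition}\label{step}
Let $a$ be a symmetric medium with effective matrix $A$, let $\Phi$ be as in
Theorem \ref{t2}, and let $\eps>0$, $R\ge1$. There exist a symmetric medium $a'$,
with effective matrix $A'$, and an integer $N\ge R$ such that:
\begin{itemize}
\item[(a)] $|A'_{11}-A_{11}|\le\eps$ and $A'_{22}\le\eps$;
\item[(b)] the stationary walk in $a'$ satisfies
$P\big[\sup_{s\le N^2/\eps}|X_s-X_0|>\eps N\big]\le\eps$;
\item[(c)] for all sites $x$ outside a periodic set of density at most $\eps$, the
media $a$ and $a'$ agree at all times on the bonds within distance $R$ of $x$;
\item[(d)] $\av{\Phi(1/a'_i)}\le\av{\Phi(1/a_i)}+\eps$ for $i=1,2$.
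\end{itemize}
\end{proposition}

We first define $a'$. Let $n$ and $w$ be large integers, to be chosen in this
order, and put
\[
m=n^4,\qquad \ell=n^2m^3w,\qquad N=n\ell,\qquad \theta=m^3w^2,\qquad\delta=2m^3w .
\]
Divide the \emph{block} $[0,\ell)\times[0,mw)$ of $\bb Z^2$ into rectangles as
follows. The \emph{column} is $[0,w)\times[0,mw)$. For $1\le i\le m$, the rows
$(i-1)w\le x_2<iw$ form \emph{level} $i$. Their part outside the column is split
into three rectangles:
\[
\begin{array}{ll}
\text{the \emph{outlet},}& w\le x_1<(m+1)w;\\
\text{the \emph{lane},}& (m+1)w\le x_1<\ell-mw;\\
\text{the \emph{inlet},}& \ell-mw\le x_1<\ell .
\end{array}
\]
Extend this pattern, with its labels, to $\bb Z^2$ by horizontal translations by
$\ell$ and by reflections in the lines $x_2\in mw\bb Z-\frac12$. Each column then
has $m$ inlets on its left and $m$ outlets on its right. A column, an inlet and
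an outlet have $mw^2$ sites each.

\begin{definition}\label{device}
The medium $a'$ equals $a$ on the bonds inside a lane, and equals $1$ on the
bonds inside a column, an inlet or an outlet. At a given time, a bond joining two
different rectangles is of one of three kinds.
\begin{itemize}
\item[(i)] A \emph{link} joins a lane to its inlet or to its outlet. Its rate is
$(m^3w)^{-1}$.
\item[(ii)] An \emph{open gate} has rate $(m^2w)^{-1}$. With time read modulo
$2m\theta$, the bonds between a column and its inlet of level $i$ are open gates
during $[(i-1)\theta,i\theta)$. Those between a column and its outlet of level $i$
are open gates during $[(2m-i)\theta,(2m-i+1)\theta)$.
\item[(iii)] In all other cases the bond is \emph{closed}, and its rate is
$(m^9w)^{-1}$.
\end{itemize}
\end{definition}

This is a symmetric medium. All rectangles have sides at least $w$, so the bonds
joining different rectangles have density at most $C/w$. The next lemma provides
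the discontinuous part of the test function.

\begin{lemma}\label{pair}
There is an admissible pair $(f,p)$ with the following properties.
\begin{itemize}
\item[(a)] At each time $f$ is constant on each rectangle. On a lane of level $i$
it equals $i\delta$. On a column it equals $0$ or $m\delta$ at all times in
$m\theta\bb Z$.
\item[(b)] $p=e_1$ on the bonds inside a lane, and $\av{p_1}=1$.
\item[(c)] If $\mathbf 1_{\rm out}$ is the indicator of the bonds that are not
inside a lane, then
\[
\sum_{i=1}^2\Big\langle\Big[\mathbf 1_{\rm out}\,
\big(p^2/a'+a'(\nabla f)^2+a'\big)\Big]_i\Big\rangle\le Cn^{-2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $p=e_1$ inside the lanes, $p=1$ on links, $p=2m$ on open gates and $p=0$ on
closed bonds. Inside the other rectangles we choose $p$ so that $\dv p$ is
constant on each of them. In an inlet or an outlet, interpolate linearly along
the rows. In a column, exactly $w$ gates are open at each time, all at one level.
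Spread the flux of each of them evenly along its row. Each of the $w$ vertical
lines of the column then receives or loses a total flux $2m$, which we spread
evenly along that line. In this way $|p|\le2m$ on every bond.

Define $f$ by $\p_tf=-\dv p$, with $f(0,\cdot)=0$ on the columns and
$f(0,\cdot)=i\delta$ on the other rectangles of level $i$. On a lane $f$ does not
change. A column receives the flux $2mw$ during $[0,m\theta)$ and loses the same
flux during $[m\theta,2m\theta)$. Its value therefore changes at speed
$2/w=\delta/\theta$, from $0$ up to $m\delta$ and back. This value lies in
$[(i-1)\delta,i\delta]$ whenever the open gates are at level $i$. An inlet
receives the flux $w$ at all times, and loses the flux $2mw$ during a fraction
$1/(2m)$ of the period. Its value is thus periodic, and stays within
$2m\theta w/(mw^2)=\delta$ of $i\delta$. The same holds for an outlet. So $(f,p)$
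is admissible and satisfies (a).

Averaging the equation $\p_tf+\dv p=0$ over $t$ and $x_2$ shows that the average
of $p_1$ over these two variables does not depend on $x_1$. It equals $1$ in the
lanes, which proves (b).

By the description above, $|\nabla f|$ is at most $\delta$ on links, $2\delta$ on
open gates and $(m+1)\delta$ on closed bonds, and it vanishes on all other bonds.
At a fixed time, the bonds of one block contribute as follows.
\[
\begin{array}{l|c|c}
&\text{number of bonds}&\text{bound on }p^2/a'+a'(\nabla f)^2+a'\\ \hline
\text{inside a column, inlet or outlet}&Cm^2w^2&Cm^2\\
\text{links}&2mw&Cm^3w\\
\text{open gates}&w&Cm^4w
\end{array}
\]
Each line gives at most $Cm^4w^2$, and a block has $n^2m^4w^2$ sites. The closed
bonds add at most $Cw^{-1}(m^9w)^{-1}m^8w^2=C/m$ to the average. This proves (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
\textbf{(a)} Write $D=A_{11}$, $\varphi=\varphi_{e_1}$ and $J=J_{e_1}$ for the
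medium $a$. By symmetry $\av J=De_1$. Let $\bar J(t)$ be the spatial mean of
$J(t,\cdot)$, and define the periodic vector field
\[
v=\nabla\Delta^{-1}\varphi-\int_0^t\big(\bar J(s)-De_1\big)\,ds ,
\]
where $\Delta$ is inverted on the spatial period torus. Then $\dv v=\varphi$. The
field $J-De_1+\p_tv$ has zero divergence and zero spatial mean. Hence there is a
bounded periodic function $\sigma$ such that
\[
J=De_1-\p_tv+\curl\sigma,\qquad
\curl\sigma(x)=\big(\sigma(x)-\sigma(x-e_2),\ \sigma(x-e_1)-\sigma(x)\big).
\]
The functions $v$, $\p_tv$ and $\sigma$ are bounded by $C(a)$.

Let $\chi$ be the indicator of the sites that belong to a lane and are at distance
at least $3$ from the complement of that lane. Since $\dv\curl=0$, the pair
\[
\psi=Df+\dv(\chi v),\qquad j=Dp-\p_t(\chi v)+\curl(\chi\sigma)
\]
is admissible. Time derivatives and curls have zero average, so $\av{j_1}=D$.

Consider $r=j-a'(e_1+\nabla\psi)$. On the bonds of a lane at distance more than $6$
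from its complement we have $j=J$ and $\nabla\psi=\nabla\varphi$, so $r=0$. The
remaining bonds inside the lanes have density at most $C/w$, and on them
$r^2/a'\le C(a)$. On all other bonds $r=Dp-a'e_1-Da'\nabla f$, with $D\le1$. By
Lemma \ref{test} and Lemma \ref{pair}(c),
\begin{equation}\label{a11}
|A'_{11}-D|^2\le\|r\|^2_{1/a'}\le Cn^{-2}+C(a)w^{-1}.
\end{equation}

For the vertical direction take $\psi=mw\lfloor x_2/(mw)\rfloor-x_2$ and $j=0$. The
field $e_2+\nabla\psi$ equals $mw$ on the vertical bonds between two blocks and
vanishes elsewhere. These bonds are closed and have density $1/(mw)$. Lemma
\ref{test} gives
\begin{equation}\label{a22}
|A'_{22}|^2\le mw\,(m^9w)^{-1}=m^{-8}.
\end{equation}

\smallskip
\textbf{(b)} Put $t=nN^2=n^7m^6w^2$ and $\kappa=n^{-1/3}$. For the stationary walk
in $a'$, consider the following three events.
\begin{itemize}
\item The walk starts in a lane whose level lies in $[\kappa m,(1-\kappa)m]$. This
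fails with probability at most $C\kappa$.
\item It crosses no closed bond before time $t$. The expected number of such
crossings is at most $Ctw^{-1}(m^9w)^{-1}=Cn^{-5}$.
\item $\sup_{s\le t}|f(s,X_s)-f(0,X_0)|<\kappa m\delta$. By Lemma \ref{pair},
$\|\nabla f\|_{a'}^2+\|p\|_{1/a'}^2\le C(a)$. Since $m\delta=2nN$, Lemma \ref{fb}
shows that this event fails with probability at most
$C(a)/(\kappa^2n)=C(a)\kappa$.
\end{itemize}
Suppose that all three occur. Then $0<f(s,X_s)<m\delta$ for $s\le t$. By Lemma
\ref{pair}(a), the walk is never in a column at the end of a half-period of the
gates. During a half-period, the gates of a column open on one side only. Thus
the walk always leaves a column on the side from which it entered. It therefore
stays in the union of its initial block and the next column to the right.
Consequently
\begin{equation}\label{trap}
P\Big[\sup_{s\le nN^2}|X_s-X_0|>3N/n\Big]\le C(a)\,n^{-1/3}.
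\end{equation}

\smallskip
\textbf{(c) and (d)} The two media agree inside the lanes. So the exceptional
sites in (c) have density at most
\begin{equation}\label{dens}
C(mw/\ell+R/w)\le C(1/n+R/w).
\end{equation}
Inside every rectangle $a'\ge a$. Hence
\begin{equation}\label{mom}
\av{\Phi(1/a_i')}\le\av{\Phi(1/a_i)}+C\,\Phi(m^9w)/w .
\end{equation}

The constants in \eqref{a11}--\eqref{mom} do not depend on $n$ or $w$. Choosing
first $n$ and then $w$ large enough, we obtain all four assertions and $N\ge R$.
\end{proof}

\section{Scaling Limit}\label{s4}

Theorem \ref{t3} is an immediate consequence of Theorems \ref{t2} and \ref{t1} and
of the following statement.

\begin{proposition}\label{hydro}
If the walk has diffusion matrix $A$ along a sequence, then the hydrodynamic limit
holds with matrix $A$ along that sequence.
\end{proposition}

We prove Theorem \ref{t2} in Subsection \ref{ss1}, Theorem \ref{t1} in Subsection
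\ref{ss2} and Proposition \ref{hydro} in Subsection \ref{ss3}.

\subsection{Two limit points in dimension $d\ge2$}\label{ss1}

It suffices to treat $d=2$. For $d\ge3$, let $a_1$ and $a_2$ depend only on
$(t,x_1,x_2)$ and put $a_i=1$ for $i\ge3$. The last $d-2$ coordinates of the walk
are then simple random walks, independent of each other and of the first two.

Put $\eps_k=2^{-k}\eps$, $a^0\equiv1$ and $R_1=1$. Fix a bounded metric for the weak
convergence of laws on the Skorohod space. Given the symmetric medium $a^{k-1}$
and the number $R_k$, we make three choices.

First, apply Proposition \ref{step} with $\eps_k$ and $R_k$. This gives a symmetric
medium $a^k$, with effective matrix $A^k$, and an integer $N_k\ge R_k$.

Next, consider the distance between the law of $B^{A^k}$ and the law of
$\{N^{-1}X_{tN^2}\}$ in a translate of $a^k$. By \eqref{perclt} and dominated
convergence, its average over the translates tends to zero. Choose $N=N_k'>N_k$
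for which this average is at most $\eps_k$.

Finally, choose $R_{k+1}>N'_k$ so large that, for any rates bounded by one, the walk
makes more than $R_{k+1}-2$ jumps before time $k(N_k')^2$ with probability at most
$1/k$.

Let $L_k$ be a period of $a^k$ in all three variables, chosen so that $L_k$ divides
$L_{k+1}$. Let $\Omega$ be the inverse limit of the compact groups
$(\bb R\times\bb Z^2)/(L_k\bb Z)^3$, and let $\bb P$ be its Haar measure. The group
$\bb R\times\bb Z^2$ acts on $\Omega$ by translations. Its image in $\Omega$ is
dense, so the action is ergodic. Each $a^k$ defines an environment on $\Omega$,
distributed as a uniform translate of the medium $a^k$.

By Proposition \ref{step}(c) and the Borel--Cantelli lemma, almost surely and for
all large $k$, the environments $a^{k-1}$ and $a^k$ agree at all times within
distance $R_k$ of the origin. Since $R_k$ increases to infinity, the sequence $a^k$
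is almost surely eventually constant on each bond, simultaneously for all times.
Call the limit $a$, and set $a=1$ on the invariant null set where this fails. Then
$0<a_i\le1$. By Proposition \ref{step}(d) and Fatou's lemma,
$\bb E\,\Phi(1/a_i)\le\Phi(1)+\eps$.

Almost surely, for large $k$, we have $a=a^k$ within distance $R_{k+1}$ of the
origin. The walks in $a$ and in $a^k$ can then be coupled so that they agree up to
time $k(N'_k)^2$ with probability at least $1-1/k$. It is therefore enough to study
the walk in $a^k$ on the scales $N_k$ and $N'_k$.

By Proposition \ref{step}(a), $A^k\to\diag(D,0)$ with $1-\eps\le D\le1$. The
distances used to define $N_k'$ have summable expectations, so they tend to zero
almost surely. The walk thus has diffusion matrix $\diag(D,0)$ along $\{N_k'\}$.
By Proposition \ref{step}(b), the probabilities, given $\omega$, that the walk in
$a^k$ satisfies
\[
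\sup_{s\le N_k^2/\eps_k}|X_s|>\eps_kN_k
\]
also have summable expectations. So the diffusion matrix along $\{N_k\}$ is zero.
This proves Theorem \ref{t2}. \qed

\subsection{Uniqueness of the limit in dimension one}\label{ss2}

Let $d=1$. For a positive integer $K$, let $\av{\cdot}_N$ denote the average over
\[
Q_N=[0,KN^2]\times\{x\in\bb Z:|x|\le KN\}.
\]
We use the ergodic theorem in the following form \cite[Chapter 6]{k}. If
$F\in L^1(\bb P)$, the averages of $F(t,x)$ over an increasing sequence of
rectangles whose sides tend to infinity converge almost surely to $\bb E\,F$.

By Poincar\'e recurrence, almost surely either $a(t,0)=0$ for almost all $t$, or
\begin{equation}\label{alive}
\int_0^\infty a(t,0)\,dt=\int_{-\infty}^0a(t,0)\,dt=\infty .
\end{equation}
If the first case has positive probability, then $\bb E\,T=\infty$, and by
ergodicity there are almost surely bonds that never open on both sides of the
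origin. The walk is then bounded, and Theorem \ref{t1} holds with $D=0$. From now on
we assume that \eqref{alive} holds almost surely.

\begin{definition}
A \emph{stationary slope} is a random variable $V\ge0$ with $\bb E\,V=1$ and
$0<\bb E[aV^2]<\infty$, such that almost surely $V(t,x)$ is locally absolutely
continuous in $t$ and
\begin{equation}\label{dual}
\p_tV+\Delta(aV)=0 .
\end{equation}
\end{definition}

The next lemma follows the scheme of \cite{b,bp}.

\begin{lemma}\label{positive}
If a stationary slope $V$ exists, the walk has diffusion coefficient
$D=\bb E[aV^2]$ along the whole sequence.
\end{lemma}

\begin{proof}
Put $J=aV$. By \eqref{dual}, there is a function $\Psi(t,x)$ with
\[
\Psi(0,0)=0,\qquad\nabla\Psi=V,\qquad\p_t\Psi=-\dv J .
\]
It is non-decreasing in $x$, and $M_t=\Psi(t,X_t)$ is a locally square integrable
martingale with bracket
\[
\int_0^t\big[(aV^2)(s,X_s)+(aV^2)(s,X_s-1)\big]\,ds .
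\]

The transition probabilities of $X$ are doubly stochastic, so $\bb P$ is invariant
for the Markov process $\tau_{t,X_t}\omega$. It is also ergodic. Indeed, given
$\omega$, the event $X_t=0$ has positive probability for every $t$, and by
\eqref{alive} so does $X_t=1$ for large $t$. An invariant set of the process is
therefore almost surely invariant under each $\tau_{t,0}$ and under $\tau_{0,1}$.

By Birkhoff's theorem, the bracket of $N^{-1}M_{tN^2}$ converges almost surely to
$2Dt$. The same theorem, applied to $aV^2\mathbf 1\{V>R\}$ with $R$ arbitrarily
large, shows that the part of the bracket due to rescaled jumps larger than any
fixed $\eps>0$ tends to zero. These two facts imply that $N^{-1}M_{tN^2}$ converges
in law to $B^D$ for almost every $\omega$, see \cite[Theorem VIII.3.33]{js}.

We claim that almost surely
\begin{equation}\label{sub}
N^{-1}\Psi(tN^2,\lfloor uN\rfloor)\longrightarrow u,
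\quad\text{locally uniformly in }(t,u)\in\bb R_+\times\bb R .
\end{equation}
As $|x|\to\infty$, the ratio $\Psi(0,x)/x$ converges to the conditional expectation
of $V$ given the spatially invariant events. For fixed $t$, the sequence
$\Psi(t,x)-\Psi(0,x)$ is stationary in $x$ and integrable, hence $o(|x|)$. So the
limit is also invariant in time, and it equals $1$. This proves \eqref{sub} at
$t=0$. For $G\in C_c^\infty(\bb R)$, a summation by parts gives
\[
\frac1{N^2}\sum_xG(\tfrac xN)\big[\Psi(tN^2,x)-\Psi(0,x)\big]
=\frac1{N^3}\int_0^{tN^2}\!\sum_xN\big[G(\tfrac{x+1}N)-G(\tfrac xN)\big]J(s,x)\,ds .
\]
By the ergodic theorem, the non-negative functions $J(tN^2,\lfloor uN\rfloor)$
converge vaguely to the constant $\bb E\,J$. The right hand side thus tends to
$t\,\bb E J\int G'=0$, locally uniformly in $t$. Taking for $G$ probability
densities supported just to the left and just to the right of $u$, and using that
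$\Psi$ is monotone in $x$, we obtain \eqref{sub}.

By \eqref{sub}, $N^{-1}|M_s-X_s|$ tends to zero uniformly until $(s,X_s)$ leaves
$Q_N$. Since $K$ is arbitrary, $X$ and $M$ have the same scaling limit.
\end{proof}

We turn to the case in which there is no stationary slope. Let $H:\bb R\to[0,1]$
be smooth and non-decreasing, with $H'$ of compact support. For $0\le s\le KN^2$
put
\[
h_N(s,x)=E^\omega_{s,x}\big[H(X_{KN^2}/N)\big],\qquad V_N=N\nabla h_N .
\]
Then $\p_sh_N+\bb L_sh_N=0$. Hence $V_N$ solves \eqref{dual} with non-negative
terminal data, and $V_N\ge0$. Write $g=h_N-H(\cdot/N)$. This function belongs to
$\ell^2(\bb Z)$, vanishes at time $KN^2$ and satisfies
\[
\frac d{ds}\sum_xg^2=2\sum_xa\,\nabla h_N\nabla g
\ge\sum_xa(\nabla h_N)^2-\sum_x\big(\nabla H(\cdot/N)\big)^2 .
\]
Integrating in time, and using also $\sum_xV_N(s,x)\le N$, we get
\begin{equation}\label{bounds}
\av{V_N}_N\le1,\qquad\av{aV_N^2}_N\le C(H).
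\end{equation}

The following lemma is the main step. Its proof takes a two-scale limit along a
typical realization, a device due to Zhikov and Piatnitski \cite{zp}.

\begin{lemma}\label{null}
If no stationary slope exists, then almost surely $\av{aV_N}_N\to0$ for all $H$ and
$K$.
\end{lemma}

\begin{proof}
For $R\in\bb N\cup\{\infty\}$ and $F\ge0$, define
\begin{align*}
\mc K_RF(t,x)&=\sum_\pm\int_t^{t+R}e^{-2\int_t^ra(s,x)ds}\,F(r,x\pm1)\,dr,\\
\mc K^*_RF(t,x)&=\sum_\pm\int_{t-R}^te^{-2\int_r^ta(s,x\pm1)ds}\,F(r,x\pm1)\,dr .
\end{align*}
Evaluated at $(0,0)$, these formulas define operators on random variables which are
adjoint with respect to $\bb P$. By \eqref{alive},
\begin{equation}\label{mass}
\mc K^*_\infty a=1 .
\end{equation}
Variation of constants in \eqref{dual} and the positivity of $V_N$ give
\begin{equation}\label{duh}
V_N\ge\mc K_R(aV_N)\quad\text{for }0\le t\le KN^2-R .
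\end{equation}

Let $\mc C_+$ be a countable set of bounded non-negative random variables which is
dense in the positive cone of $L^2(\bb P)$. Let $\mc C$ be the rational span of
\[
G,\qquad\sqrt a,\qquad\sqrt a\,\mc K_R^*1,\qquad\sqrt a\,\mc K_R^*(\sqrt a\,G),
\qquad G\in\mc C_+,\ R\in\bb N .
\]
Almost every $\omega$ satisfies $\av{G^2}_N\to\bb E\,G^2$ for all $G\in\mc C$ and all
$K$. Fix such an $\omega$. Suppose that, for some $H$ and $K$, the averages
$\av{aV_N}_N$ have a positive limit along a subsequence. By \eqref{bounds}, along a
further subsequence $\av{\sqrt a\,V_NG}_N$ converges for all $G\in\mc C$, and the
limit is bounded by a constant times $\|G\|_{L^2(\bb P)}$. So there is
$Z\in L^2(\bb P)$, $Z\ge0$, such that
\[
\av{\sqrt a\,V_NG}_N\longrightarrow\bb E[ZG],\qquad G\in\mc C .
\]
Put $J=\sqrt a\,Z$ and $V=\mc K_\infty J$. The choice $G=\sqrt a$ shows that
$\bb E\,J>0$.

Multiply \eqref{duh} by a bounded function $F\ge0$, average, and change the order of
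integration. For finite $R$ this gives
\[
\av{V_NF}_N\ge\av{aV_N\,\mc K_R^*F}_N-o(1).
\]
The error comes from a boundary layer of $Q_N$ of vanishing relative volume, and it
is controlled by the second bound in \eqref{bounds}. Taking $F=1$ and then letting
$R\to\infty$, we find $\bb E\,V\le1$. Taking $F=\sqrt a\,G$ with $G\in\mc C_+$, we
find in the same way that $Z\ge\sqrt a\,V$. Hence
$\bb E[aV^2]\le\bb E\,Z^2<\infty$ and $J\ge aV$. On the other hand, \eqref{mass} gives
\[
\bb E[aV]=\bb E[J\,\mc K_\infty^*a]=\bb E\,J .
\]
Therefore $J=aV$, that is, $V=\mc K_\infty(aV)$ with $\bb E[aV]>0$.

The integral that defines $V(t,x)$ is finite for almost every $t$, hence for every
$t$. Differentiating it, we get \eqref{dual}. Thus $V/\bb E\,V$ is a stationary
slope, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
If a stationary slope exists, Lemma \ref{positive} applies, and $D>0$. Suppose that
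none exists. We show that the walk has diffusion coefficient zero and that
$\bb E\,T=\infty$.

For $G\in C_c^\infty((-K,K))$, the equation for $h_N$ and a summation by parts give,
for large $N$,
\[
\sup_{0\le s\le KN^2}\Big|\frac1N\sum_xG(\tfrac xN)\big[h_N(s,x)-H(\tfrac xN)\big]\Big|
\le C(G,K)\,\av{aV_N}_N .
\]
By Lemma \ref{null} and the monotonicity of $h_N$ in $x$,
\begin{equation}\label{frozen}
\sup_{0\le s\le KN^2}|h_N(s,\lfloor uN\rfloor)-H(u)|\longrightarrow0
\quad\text{for }|u|<K .
\end{equation}
Choose $H$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[\eps,\infty)$, where
$0<\eps<1$. The non-negative martingale $h_N(s,X_s)$ starts from $o(1)$, and its value
is $1-o(1)$ when $X_s=\lfloor\eps N\rfloor$. By optional stopping, the probability of
reaching this site before time $KN^2$ tends to zero. The same argument with $1-h_N$
and a translate of $H$ applies to $\lfloor-\eps N\rfloor$. Thus $D=0$.

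Assume now that $\bb E\,T<\infty$. Let
$I(s,x)=\{r\le s:\int_r^sa(r',x)\,dr'<1\}$. The integral of $a(\cdot,x)$ over
$I(s,x)$ equals $1$, and the set of times $s$ such that $r\in I(s,x)$ has length
$T(r,x)$. By stationarity, the length $|I(0,0)|$ has the same law as $T$. Since
$T(r,0)\le|r|+T$ for $r\le0$, stationarity also gives
\begin{equation}\label{palm}
\bb E[aT^2]=\bb E\int_{I(0,0)}(aT)(r,0)\,dr\le\bb E\big[|I(0,0)|+T\big]=2\,\bb E\,T .
\end{equation}

Take $K=1$ and $H$ as above with $\eps=1/2$. Almost surely, for large $N$, we have
$\int_0^{N^2/2}a(r,x)\,dr\ge1$ for all $|x|\le N$. Otherwise, for some such $x$, we
would have $T(r,x)\ge N^2/4$ for all $r\in[0,N^2/4]$. Then $\av T_N\ge N/48$, which
by the ergodic theorem happens only finitely often. Hence $I(s,x)\subset[0,N^2]$ for
$s\in[N^2/2,N^2]$ and $|x|\le N$.

By \eqref{dual}, $\p_tV_N\le2aV_N$. So $V_N(s,x)\le e^2V_N(r,x)$ for $r\in I(s,x)$,
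and
\[
V_N(s,x)\le e^2\int_{I(s,x)}(aV_N)(r,x)\,dr .
\]
By \eqref{frozen}, $\sum_{|x|\le N}V_N(s,x)\ge N/2$ for all $s$ when $N$ is large.
Summing the last display over $x$ and integrating over $s\in[N^2/2,N^2]$, we get
$\av{aV_NT}_N\ge c$ for large $N$, with an absolute constant $c>0$. However, for every
$R$,
\[
\av{aV_NT}_N\le R\,\av{aV_N}_N
+\av{aV_N^2}_N^{1/2}\,\av{aT^2\mathbf 1\{T>R\}}_N^{1/2}.
\]
By Lemma \ref{null}, \eqref{bounds} and \eqref{palm}, the right hand side vanishes
when $N\to\infty$ and then $R\to\infty$. This is a contradiction, so
$\bb E\,T=\infty$.
\end{proof}

\subsection{Convergence of the empirical measure}\label{ss3}

Here we prove Proposition \ref{hydro}. Implications of this kind are known, see
\cite{rss,cfs}. We include the argument because we need it along subsequences and
for degenerate matrices. Below, $N$ runs through the given sequence.

By linearity and approximation, we may assume that $H\in C_c(\bb R^d)$ is
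non-negative, bounded by one and $1$-Lipschitz. For $0\le s\le tN^2$ put
\[
H^N_s(x)=E^\omega_{s,x}\big[H(X_{tN^2}/N)\big].
\]
This test function solves $\p_sH^N_s+\bb L_sH^N_s=0$. Therefore
\begin{equation}\label{cons}
\sum_xH^N_s(x)=\sum_xH(\tfrac xN),\qquad
2\int_0^{tN^2}\sum_{x,i}a_i\,(\nabla_iH^N_s)^2\,ds\le\sum_xH(\tfrac xN)^2 .
\end{equation}
The process $N^{-d}\sum_xH^N_s(x)\eta_s(x)$ is a martingale with bracket
\[
N^{-2d}\int_0^s\sum_{x,i}a_i(r,x)\,\big(\nabla_iH^N_r(x)\big)^2
\big(\eta_r(x+e_i)-\eta_r(x)\big)^2\,dr ,
\]
which is $O(N^{-d})$ by \eqref{cons}. Its final value is $\pi^N_t(H)$. To identify its
initial value, we show that for almost every $\omega$, simultaneously for all $H$ and
$t$,
\begin{equation}\label{l1}
N^{-d}\sum_x\big|H_0^N(x)-S^A_tH(\tfrac xN)\big|\longrightarrow0 .
\end{equation}

Fix an integer $K\ge t$. Let $\beta_N(\omega)$ be the supremum of
\[
\big|E^\omega_{0,0}[G(X_{sN^2}/N)]-S^A_sG(0)\big|
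\]
over $s\le K$ and over the $1$-Lipschitz functions $G$ bounded by one. By hypothesis
$\beta_N\to0$ almost surely. The summand in \eqref{l1} is at most
$\beta_N(\tau_{0,x}\omega)$. Apply the spatial ergodic theorem to the bounded random
variable $\sup_{N\ge M}\beta_N$, and let $M\to\infty$. This shows that, for every $R$,
the part $|x|\le RN$ of \eqref{l1} tends to zero. Both $H^N_0$ and $S^A_tH(\cdot/N)$ are
non-negative, and their normalized sums converge to $\int H\,du$. So the upper limit
of the remaining part is at most $2\int_{|u|>R}S^A_tH\,du$. Letting $R\to\infty$
proves \eqref{l1}.

Since $0\le\eta_0\le1$ and the measures $\mu_N$ are associated to $\gamma$, it follows
from \eqref{l1}, after truncating $S_t^AH$ outside a large ball, that the initial value
of the martingale converges in probability to
\[
\int\gamma\,S_t^AH\,du=\int H\,S^A_t\gamma\,du .
\]
This proves Proposition \ref{hydro}, and with it Theorem \ref{t3}. \qed

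\end{document}
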